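# THE CAUCHY PROBLEM FOR A HEISENBERG FERROMAGNET ON A SPIRAL-LOGARITHMIC BACKGROUND

Claude

*Autonomous unpublished manuscript*

**Abstract**

The cylindrically symmetric Heisenberg model is linearized exactly in a space of fields that contains all logarithmic spirals and their square-integrable perturbations. This gives global well-posedness, a full derivative below the energy, on a dense subset of that space which cannot be enlarged. Perturbations of a spiral, of any size, converge to a self-similar solution whose central spin is found in closed form. N-soliton solutions are obtained for every pitch.

PACS numbers: 75.10.-b

Structures in which the magnetization turns steadily from point to point are familiar in magnetism [1]. In the plane, the isotropic exchange model has solutions that wind logarithmically with the distance from a centre [2,3], and Gutshabash [2] proposed one of them as a background for solitons. Their energy is infinite, so the available large-data theory does not say how they or their perturbations evolve.

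In this work the finite-parameter family considered in [2] is replaced by the general solution of the Cauchy problem on such a background, together with its behaviour at large times.

The model is

$$\mathbf S_t=\mathbf S\times\Big(\mathbf S_{xx}+\frac1x\mathbf S_x\Big)=(y\,\mathbf S\times\mathbf S_y)_y,\qquad |\mathbf S|=1,\quad y=\frac{x^2}{4},\tag{1}$$

where $x$ is the distance from the origin in $\mathbb R^2$. Mikhailov and Yaremchuk [4] integrated it for rapidly decaying data. The strongest large-data result known to me is that of Gustafson and Koo [5]: if $\mathbf e$ is a constant unit vector and $\mathbf S_0-\mathbf e\in H^2(\mathbb R^2)$ is radial, there is a unique global solution with $\mathbf S-\mathbf e\in L^\infty_{loc}(\mathbb R;H^2)$. They treat the gauge-transformed equation at finite energy. For equivariant maps of infinite energy, self-similar solutions and a small-data theory were given in [6]. Self-similar solutions issuing from logarithmic spirals were studied for the one-dimensional equation in [7].

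The backgrounds considered here are

$$\mathbf B=\big(\sin\alpha\cos(\kappa\ln y),\ \sin\alpha\sin(\kappa\ln y),\ \cos\alpha\big),\qquad 0<\alpha<\pi,\quad\kappa\in\mathbb R\setminus\{0\}.\tag{2}$$

Up to a rotation, the structure of [2] is the case $\alpha=\pi/2$, $\kappa=-1/2$. For $\alpha=\pi/2$ the field (2) is stationary in $x>0$. However, $\operatorname{div}(\mathbf B\times\nabla\mathbf B)=4\pi\kappa\,\mathbf e_3\delta$ on the whole plane, so it stays at rest only if a point source acts at the centre. Both the free and the stationary background are treated below.

Put $S=\mathbf S\cdot\boldsymbol\sigma$ and $Q=(I-S)/2$, where $\boldsymbol\sigma$ are the Pauli matrices. Equation (1) is the compatibility condition of a system with a variable spectral parameter [4,8]:

$$v_y=Uv,\quad v_t=Vv,\qquad U=-i\lambda Q,\quad V=y\lambda U+\tfrac12y\lambda SS_y,\quad \lambda=-\frac1{z+t}.\tag{3}$$

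Indeed, at fixed $z$ one has $U_t-V_y+[U,V]=\frac\lambda2\big(iS_t-(ySS_y)_y\big)$. The dependence of $\lambda$ on $t$ is essential. It is absent in [2], and cross-differentiation shows that system (10) of that paper has only the zero solution for $\lambda_1\ne0$. No formula of [2] is therefore used.

A *field* is a measurable map $\mathbf S:(0,\infty)\to\mathbb S^2$. Its transfer matrix is defined by

$$\Theta_y=i\lambda\Theta Q,\qquad\Theta(0,\lambda)=I.$$

It is entire in $\lambda$, unitary on $\mathbb R$ and contractive in the upper half-plane $\mathbb C_+$, and its determinant is $e_y(\lambda)=e^{i\lambda y}$. The solutions of $v_y=Uv$ are $\Theta^{-1}p$ with $p$ constant.

Let $\mathcal X$ be the set of fields with finite norm

$$\|\mathbf f\|^2=\inf_{\mathbf h}\Big\{|\mathbf h(0)|^2+\int_0^\infty\big(|\mathbf f-\mathbf h|^2+|\mathbf h_y|^2\big)dy\Big\},$$

with the metric given by this norm. Since $d^2x=4\pi\,dy$, it contains all fields that differ from a constant or a spiral by an element of $L^2(\mathbb R^2)$, and all fields of finite energy. It will be shown that a field in $\mathcal X$ has a nonzero analytic column $\psi(\lambda)$ for which $\Theta^{-1}\psi$ stays bounded as $y\to\infty$. The ratio $m=\psi_2/\psi_1$ is its *Weyl function*.

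For a function $f$ in a Hardy space of $\mathbb C_+$, let $\operatorname{ord}f$ be the largest $\delta$ such that $e_\delta$ divides $f$. For a column or a matrix, take the minimum over the entries. A field has *full type* if $\operatorname{ord}\Theta(y,\cdot)=0$ for all $y$. This can fail at an exactly reversed ring: if $\mathbf S=\mathbf e_3$ on $(0,1)$ and $\mathbf S=-\mathbf e_3$ on $(1,2)$, then $\Theta(2,\lambda)=e^{i\lambda}I$. Let $\mathcal X_*\subset\mathcal X$ be the fields of full type. Let $\mathcal N$ be the set of quotients of bounded analytic functions in $\mathbb C_+$, including the constant $\infty$.

A *weak solution* on a time interval $J$ is a radial unit map in $C(J;L^2_{loc}(\mathbb R^2))$ that satisfies $\mathbf S_t=\operatorname{div}(\mathbf S\times\nabla\mathbf S)$ in distributions, with $\nabla\mathbf S/(1+x)\in L^2(\mathbb R^2\times J')$ for every compact $J'\subset J$.

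**Theorem 1.**

*(a) $\mathcal X_*$ is a dense $G_\delta$ subset of $\mathcal X$. It contains every field of $\mathcal X$ that is continuous, or locally in $H^{1/2}$, for $x>0$.*

*(b) The map $\mathbf S\mapsto m$ is a bijection of $\mathcal X_*$ onto $\mathcal N$, and*

$$m_t(\lambda)=m_0\Big(\frac{\lambda}{1+t\lambda}\Big)\tag{4}$$

*defines a continuous flow $\mathbb R\times\mathcal X_*\to\mathcal X_*$.*

*(c) Every weak solution is an orbit of this flow. The flow is the unique continuous extension of the evolution of smooth data that are constant near infinity. That evolution has no continuous extension to any point of $\mathcal X\setminus\mathcal X_*$, even with values in $C([0,t_0];L^2_{loc})$, $t_0>0$.*

*(d) On $\mathcal X_*\cap(\mathbf e+L^2(\mathbb R^2))$ the flow conserves $\|\mathbf S-\mathbf e\|_{L^2}$ and is continuous in $L^2$.*

Write $s=\sin(\alpha/2)$ and $c=\cos(\alpha/2)$, and let $R_L$ be the rotation about $\mathbf e_3$ through the angle $\kappa\ln L$.

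**Theorem 2.**

*(a) The Weyl function of the spiral (2) is*

$$m_B=\gamma\,(-i\lambda)^{-i\kappa},\qquad\gamma=\frac sc\,\frac{\Gamma(1+i\kappa)\,\Gamma(1-i\kappa c^2)}{\Gamma(1-i\kappa)\,\Gamma(1+i\kappa s^2)}.\tag{5}$$

*Its orbit $\boldsymbol\Sigma(y,t)$ is the only weak solution with initial value $\mathbf B$. It is real-analytic on the whole plane for $t\neq0$, and satisfies $\boldsymbol\Sigma(Ly,Lt)=R_L\boldsymbol\Sigma(y,t)$ and $y|\boldsymbol\Sigma_y|\le2|\kappa|$. At the centre,*

$$\frac{\Sigma_1+i\Sigma_2}{1+\Sigma_3}(0,t)=\gamma\,e^{\mp\pi\kappa/2}|t|^{i\kappa},\qquad\pm t>0.\tag{6}$$

*(b) Let $\mathbf S_0\in\mathcal X_*$ and $\mathbf S_0-\mathbf B=\mathbf g+\mathbf h$, where $\mathbf g,\nabla\mathbf h\in L^2(\mathbb R^2)$ and $\mathbf h\to0$ at infinity. No smallness is assumed. Then its orbit satisfies, for every $K>0$,*

$$\lim_{L\to\infty}\ \sup_{|t|\le KL}\ \frac1L\int_0^L|\mathbf S(y,t)-\boldsymbol\Sigma(y,t)|^2dy=0.\tag{7}$$

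*(c) If $\nabla\mathbf S_0\in L^2_{loc}(\mathbb R^2)$ and $\mathbf S_0-\mathbf B\in H^1(\{x>1\})$, the orbit is a weak solution, and hence the only one.*

*(d) If $\mathbf S_0\in\mathcal X_*$ equals $\mathbf B$ outside a disc, the orbit is a real-analytic solution for $t\ne0$, and $\mathbf S(0,t)=\boldsymbol\Sigma(0,t)+O(1/|t|)$.*

Several ideas in the proofs have earlier sources. For decaying data, (4) expresses the constancy of the scattering data at fixed $z$ [4,8]. Solving an integrable equation below the classical regularity by continuous extension follows the practice of [9]. Lemma 1 is a two-by-two version of Potapov's multiplicative representation and of the Brodskii–Kisilevskii uniqueness theorem [10]. Lemma 2 is an SU(2) counterpart of the Szegő theorem of Bessonov and Denisov [11]. Coprime pairs occur as half-line spectral data in [12], and Weyl functions for the related Dirac system in [13].

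I use the following facts about the Hardy spaces of $\mathbb C_+$ [14]. By the inner–outer factorization, $\operatorname{ord}(fg)=\operatorname{ord}f+\operatorname{ord}g$ for scalar functions. By the Beurling–Lax theorem, a closed subspace of $H^2(\mathbb C^2)$ invariant under $H^\infty$ equals $TH^2(\mathbb C^k)$, where $k\le2$ and $T$ is a bounded analytic matrix with isometric boundary values (an inner matrix). I write $f\wedge g=f_1g_2-f_2g_1$.

Let $\mathcal I_y$ be the set of entire $2\times2$ inner matrices with $T(0)=I$ and $\det T=e_y$. Any inner matrix whose determinant is a constant multiple of $e_y$ is entire, of exponential type at most $y$, by the reflection $T(\lambda)=\det T(\lambda)\operatorname{adj}T(\bar\lambda)^*$. Bernstein's inequality then gives

$$\|T^{(k)}(0)\|\le y^k,\qquad T\in\mathcal I_y.\tag{8}$$

In particular $\mathcal I_0=\{I\}$. The first step is the inverse problem.

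**Lemma 1.** *Let $w\in H^\infty(\mathbb C^2)$ and $\operatorname{ord}w=0$. For each $y$ there is exactly one $T_y\in\mathcal I_y$ with $T_y^{-1}w\in H^\infty$. These matrices form the transfer matrix of a field $\mathbf S[m]$ of full type, which depends only on $m=w_2/w_1$.*

*Proof.* The subspace

$$M_y=\{f\in H^2(\mathbb C^2):\operatorname{ord}(w\wedge f)\ge y\}$$

is closed and invariant, and it contains $e_yH^2(\mathbb C^2)$ and $wH^2$. Hence $M_y=TH^2(\mathbb C^2)$ with $T$ square and inner, and both $e_yT^{-1}$ and $v=T^{-1}w$ are bounded. Thus $\det T$ divides $e_{2y}$, and a constant unitary factor brings $T$ into some $\mathcal I_d$. Now

$$w\wedge Tf=e_d\;v\wedge f,\qquad\operatorname{ord}v=0,\tag{9}$$

so the least order of $w\wedge f$ on $M_y$ is $d$. That order is also $y$, being attained on $e_yH^2(\mathbb C^2)$. Hence $d=y$.

If $T'\in\mathcal I_y$ and $T'^{-1}w$ is bounded, (9) applied to $T'$ gives $T'H^2(\mathbb C^2)\subset M_y$. Then $T^{-1}T'\in\mathcal I_0$, so $T'=T$. Two proportional columns of order zero satisfy $w'_jw=w_jw'$. Hence $\operatorname{ord}w'_j=\operatorname{ord}w_j$, and they define the same $M_y$.

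The spaces $M_y$ decrease, so $T_y^{-1}T_{y+\ell}\in\mathcal I_\ell$. Write $\partial_\lambda T_y(0)=iA(y)$. The increment $A(y+\ell)-A(y)$ is Hermitian by unitarity, nonnegative by contractivity, and has trace $\ell$. By (8),

$$T_y^{-1}T_{y+\ell}=I+i\lambda\big(A(y+\ell)-A(y)\big)+O(\ell^2).$$

Therefore $T_y$ is locally Lipschitz in $y$, and $\partial_yT=i\lambda TQ$ with $Q=A'\ge0$, $\operatorname{tr}Q=1$.

Since $w=T_yv$, we have $\operatorname{ord}T_y=0$. Let $q$ be the smaller eigenvalue of $Q$ and $\delta=\int_0^yq$. The matrix $T_y/e_\delta$ solves the same equation with $Q-qI\ge0$ in place of $Q$, so it is contractive. Hence $\delta=0$, and $Q$ is a projection of rank one almost everywhere. ∎

For the direct problem, take any field and put $M=\bigcap_y\Theta(y)H^2(\mathbb C^2)$. If $f,g\in M$, then $f\wedge g$ is divisible by every $e_y$ and so vanishes. Thus $M=\psi H^2$, where $\psi$ is zero or an inner column, unique up to a constant phase. The solution $v(y)=\Theta(y)^{-1}\psi$ satisfies $|v|\le1$ in $\mathbb C_+$. Any two bounded solutions are proportional, because their Wronskian is a multiple of $e^{-i\lambda y}$.

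The projections onto $\Theta(y)H^2(\mathbb C^2)$ converge strongly to the projection onto $M$. Applying them to reproducing kernels gives

$$\Theta(y,\lambda)\Theta(y,\lambda)^*\to\psi(\lambda)\psi(\lambda)^*,\qquad y\to\infty.\tag{10}$$

Call $\mathbf k=u^*\boldsymbol\sigma u/|u|^2$ the *direction* of a column $u$. If $u_y=-\tau Qu$ with $\tau$ real, then

$$\mathbf k_y=\tau\big(\mathbf S-(\mathbf S\cdot\mathbf k)\mathbf k\big),\qquad(\ln|u|^2)_y=-\tfrac\tau2|\mathbf S-\mathbf k|^2.\tag{11}$$

Define the tail $E(\mathbf f;Y)=\inf_{\mathbf h}\int_Y^\infty(|\mathbf f-\mathbf h|^2+|\mathbf h_y|^2)\,dy$. A field lies in $\mathcal X$ if and only if its tails are finite, and they then tend to zero as $Y\to\infty$.

**Lemma 2.** *For every field, with $E=E(\mathbf S;Y)$, one has $|v(Y,i)|^2\le e^{-E/4}$. If $E<1/4$, then also $|v(Y,i)|^2\ge1-2E$. Consequently $\mathbf S\in\mathcal X$ if and only if $\psi(i)\ne0$.*

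*Proof.* Suppose $v(Y,i)\neq0$. Apply (11) to $v$ with $\tau=-1$. Then $|\mathbf k_y|\le|\mathbf S-\mathbf k|$, and $|v|\le1$ gives

$$E\le2\int_Y^\infty|\mathbf S-\mathbf k|^2dy\le-4\ln|v(Y,i)|^2.$$

For the second inequality, let $\mathbf h$ be an absolutely continuous unit field and $p$ a unit column with direction $\mathbf h(Y)$. For $\tau>0$ put $u=(\Theta(Y)^{-1}\Theta(y))^*p$ at $\lambda=i\tau$. Then $u_y=-\tau Qu$ and $|u|\le1$. With $h=\mathbf h\cdot\boldsymbol\sigma$ one has $Qh+hQ=h-(\mathbf S\cdot\mathbf h)I$, and so

$$(u^*hu)_y=|u|^2\Big[\mathbf h_y\cdot(\mathbf k-\mathbf h)+\tfrac\tau2|\mathbf k-\mathbf h|^2-\tfrac\tau2|\mathbf S-\mathbf h|^2\Big]\ge-\tfrac1{2\tau}|\mathbf h_y|^2-\tfrac\tau2|\mathbf S-\mathbf h|^2.$$

Integrating, and using $u^*hu\le|u|^2$ and (10), we obtain

$$|v(Y,i\tau)^*p|^2\ge1-\frac12\int_Y^\infty\big(\tau^{-1}|\mathbf h_y|^2+\tau|\mathbf S-\mathbf h|^2\big)dy.\tag{12}$$

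Now take any $\mathbf h$ whose integral $E'$ in the definition of $E$ is below $1/4$. The function $|\mathbf h|-1$ has squared $H^1(Y,\infty)$ norm at most $E'$, so $|\mathbf h|\ge1/2$. Replacing $\mathbf h$ by $\mathbf h/|\mathbf h|$ multiplies the integral by at most 4. Apply (12) with $\tau=1$. ∎

**Lemma 3.** *Let $\mathbf S^n\in\mathcal X$ have columns $\psi^n$.*

*(i) If $\mathbf S^n\to\mathbf S$ in $\mathcal X$, then $\psi^n\to\psi$ locally uniformly in $\mathbb C_+$, for a suitable choice of phases.*

*(ii) If $\psi^n\to w$ locally uniformly and $\operatorname{ord}w=0$, then $\mathbf S^n\to\mathbf S[w_2/w_1]$ in $L^2_{loc}$. If $w$ is the column $\psi$ of the limit field, the convergence holds in $\mathcal X$.*

*Proof.* Convergence in $\mathcal X$ is equivalent to convergence in $L^2_{loc}[0,\infty)$ together with

$$\lim_{Y\to\infty}\limsup_{n\to\infty}E(\mathbf S^n;Y)=0.\tag{13}$$

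Necessity holds because $E^{1/2}$ is a seminorm bounded by the norm. For sufficiency, take a nearly optimal $\mathbf h$ for $E(\mathbf S^n-\mathbf S;Y)$ and multiply it by a cutoff that rises from 0 to 1 on $[Y,Y+1]$.

(i) Any limit $w$ of a subsequence of $\psi^n$ satisfies $|\Theta(y)^{-1}w|\le1$ for all $y$. Hence $wH^2\subset M$, and $w=\phi\psi$ with $|\phi|\le1$. Lemma 2 gives $|\phi(i)|^2\ge1-2E(\mathbf S;Y)$ for all large $Y$. So $\phi$ is a unimodular constant.

(ii) Along a subsequence, $Q^n$ converges weakly. The transfer matrices then converge to the solution $\tilde\Theta(y)\in\mathcal I_y$ of the limit equation, and $|\tilde\Theta(y)^{-1}w|\le1$. By Lemma 1 the weak limit is $\mathbf S[w_2/w_1]$. It has unit length, so the convergence is strong in $L^2_{loc}$. In the last case $v^n(Y,i)\to v(Y,i)$, and Lemma 2 gives (13). ∎

*Proof of Theorem 1(a).* A field that is continuous or locally $H^{1/2}$ has vanishing mean oscillation on compact subsets of $(0,\infty)$. Fix $0<y_0<Y$, and let $\mathbf h(y)$ be the normalized mean of $\mathbf S$ over $[y,y+1/\tau]$. On each subinterval of $[y_0,Y]$ of length $1/\tau$, the function $f=|\mathbf h_y|+\tau|\mathbf S-\mathbf h|$ has integral at most $\varepsilon(\tau)$, where $\varepsilon\to0$ as $\tau\to\infty$.

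Solve $u_y=-\tau Qu$ with $|u(y_0)|=1$ and $\mathbf k(y_0)=\mathbf h(y_0)$. By (11), the distance $d=|\mathbf k-\mathbf h|$ obeys $d_y\le f-\tau d/2$ while $d\le1$. Hence $d\le\varepsilon\sum_{j\ge0}e^{-j/2}\le3\varepsilon$ for large $\tau$, and (11) gives $\tau^{-1}\ln|u(Y)|\to0$. Thus $\Theta(y_0)^{-1}\Theta(Y)$ has order zero. Since $e_{y_0}\Theta(y_0)^{-1}$ is bounded, $\operatorname{ord}\Theta(Y)\le y_0$. As $y_0$ is arbitrary, the field has full type.

The set $\mathcal X\setminus\mathcal X_*$ is the union, over positive integers $Y,j$, of the closed sets on which $\|\Theta(Y,\lambda)\|\le e^{-\operatorname{Im}\lambda/j}$ throughout $\mathbb C_+$.

For density, take a unit $\mathbf h$ as in the proof of Lemma 2 and replace $\mathbf S$ by the constant $\mathbf h(n)$ on $y>n$. These fields converge to $\mathbf S$ by (13). Approximate them in $L^2$ by step fields, and join the steps by short smooth transitions. This shows that smooth fields, constant near zero and near infinity, are dense.

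*Proof of Theorem 1(b).* Each $m\in\mathcal N$ is the ratio of an inner column $\psi[m]$ whose entries have no common inner factor, and this column is unique up to a phase. For $\mathbf S[m]$,

$$M=\{f:\psi[m]\wedge f=0\}=\psi[m]H^2.$$

The entries have no common zero, so Lemma 2 shows that $\mathbf S[m]\in\mathcal X_*$. Its Weyl function is $m$.

Conversely, let $\mathbf S\in\mathcal X_*$ have column $\psi$ and Weyl function $m$. Put $\delta=\operatorname{ord}\psi$, and let $\Theta^0$ be the transfer matrix of $\mathbf S[m]$. The identity $\psi\wedge\Theta(y)f=e_y\,v\wedge f$ shows that

$$\Theta(y)H^2(\mathbb C^2)\subset\Theta^0(y-\delta)H^2(\mathbb C^2),\qquad y>\delta.$$

By full type, $\Theta(y)$ has a column $w'$ of order zero. Both $\Theta^0(y-\delta)^{-1}w'$ and $\Theta(y-\delta)^{-1}w'$ are bounded. Lemma 1 gives $\Theta^0(y-\delta)=\Theta(y-\delta)$, so $\mathbf S=\mathbf S[m]$.

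The maps $g_t(\lambda)=\lambda/(1+t\lambda)$ form a group of automorphisms of $\mathbb C_+$, and $\psi[m\circ g_t]=\psi[m]\circ g_t$. Continuity of the flow now follows from Lemma 3.

*Proof of Theorem 1(c).* Let $\mathbf S$ be a weak solution, so that $\iint\min(y,1)|\mathbf S_y|^2dy\,dt$ is finite on compact time intervals. Fix $z\in\mathbb C_+$. Then $U_t-V_y+[U,V]=0$ in distributions on $y>0$.

Denote mollification in $t$ by a superscript $\epsilon$. The derivative $V^\epsilon_y=U^\epsilon_t+[U,V]^\epsilon$ is integrable near $y=0$, and so is $|V^\epsilon|^2/y$. Hence $V^\epsilon(0,t)=0$. Let $\Phi$ solve $\Phi_y=U^\epsilon\Phi$, $\Phi(0,t)=I$. Then $Z=\Phi_t-V^\epsilon\Phi$ vanishes at $y=0$ and satisfies

$$Z_y=U^\epsilon Z+\big([U^\epsilon,V^\epsilon]-[U,V]^\epsilon\big)\Phi.$$

The bracket tends to zero in $L^1$ on bounded rectangles. Therefore $\Theta^{-1}$, which is continuous in $(y,t)$, solves the second equation of (3) for almost every $y$.

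By part (a), $\mathbf S(t)\in\mathcal X_*$ for almost every $t$. Take two such times $t_1<t_2$ in a compact interval $J'$, and let $p_j\ne0$ be the value of the column of $\mathbf S(t_j)$ at $\lambda(t_j)$. The solution $\Theta^{-1}p_j$ has length at most 1 at time $t_j$. Evaluate the Wronskian at $t_2$ and apply Gronwall's inequality to $\Theta^{-1}p_1$:

$$|p_1\wedge p_2|\le\exp\Big(-y\operatorname{Im}\lambda(t_2)+Cy\int_{t_1}^{t_2}(1+|\mathbf S_y|)\,dt\Big).$$

Here $C$ and a positive lower bound for $\operatorname{Im}\lambda$ depend only on $z$ and $J'$. There are admissible $y_n\to\infty$ with $\int_{J'}|\mathbf S_y(y_n,t)|\,dt\to0$. Hence $p_1\wedge p_2=0$ whenever $t_2-t_1$ is below a fixed threshold.

It follows that $m_t(-1/(z+t))$ is the same at all these times, which is (4). By continuity in $L^2_{loc}$, the solution agrees with an orbit at every time. This applies to the solutions of [5], and density gives the assertion on extension.

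Now let $\mathbf S_0\in\mathcal X\setminus\mathcal X_*$ have column $\psi$ and Weyl function $m$, and let smooth data $\mathbf S_0^n$ tend to $\mathbf S_0$. The column $\psi\circ g_t$ has positive order only if the singular measure of a nonzero entry of $\psi$ has an atom at $1/t$. This happens for at most countably many $t$. For all other $t$, Lemma 3 gives $\mathbf S^n(t)\to\mathbf S[m\circ g_t]$ in $L^2_{loc}$. As $t\to0$, these fields tend to $\mathbf S[m]$, which has full type and so differs from $\mathbf S_0$. Thus $\mathbf S^n$ cannot converge in $C([0,t_0];L^2_{loc})$.

*Proof of Theorem 1(d).* Let $p$ be a unit column with direction $\mathbf e$, and put $a=p^*\psi$. Differentiating $|\Theta^*p|^2$ in $y$ and using (10) gives

$$1-|a(\lambda)|^2=2\operatorname{Im}\lambda\int_0^\infty|Q\Theta^*p|^2dy.$$

As $\lambda\to0$, the integrand tends to $|\mathbf S-\mathbf e|^2/4$. Fatou's lemma gives one inequality in

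$$\int_0^\infty|\mathbf S-\mathbf e|^2dy=2\liminf_{\lambda\to0}\frac{1-|a(\lambda)|^2}{\operatorname{Im}\lambda},$$

and (12) with $Y=0$, $\mathbf h=\mathbf e$ gives the other. The right side is unchanged by $a\mapsto a\circ g_t$, because $\operatorname{Im}g_t(\lambda)/\operatorname{Im}\lambda\to1$. This proves conservation. Convergence in $L^2_{loc}$ together with convergence of the norms gives convergence in $L^2$. ∎

Before turning to the spiral, we relate the Weyl function to the spin at the centre.

**Lemma 4.** *Let $m_0=w_2/w_1$ with $w\in H^\infty(\mathbb C^2)$. Suppose $w$ continues analytically to the point $1/t_0$ and does not vanish there. Then, for $t$ near $t_0$, the orbit is a real-analytic solution of (1) on the whole plane, and*

$$\frac{S_1+iS_2}{1+S_3}(0,t)=m_0(1/t).\tag{14}$$

*Proof.* Regard $w$ as a function of $z$ through the argument $-1/z$, and put $f^\#(z)=\overline{f(\bar z)}$. In a small closed disc $\Delta$ centred at $-t_0$, the matrix

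$$G=(w_1w_1^\#+w_2w_2^\#)^{-1/2}\begin{pmatrix}w_1&-w_2^\#\\w_2&w_1^\#\end{pmatrix}$$

is analytic, and it lies in SU(2) for real $z$. Let $-t$ be interior to $\Delta$, and let $\Theta$ be the transfer matrix at time $t$, taken at $\lambda=-1/(z+t)$. Put $H=\Theta^{-1}G\operatorname{diag}(1,e^{i\lambda y})$.

In the upper half-disc, the first column of $H$ is bounded by Lemma 1, since $w\circ g_t$ has order zero. The second is bounded because $e_y\Theta^{-1}=\operatorname{adj}\Theta$. As $H\in\mathrm{SU}(2)$ for real $z\ne-t$, reflection bounds it in the lower half-disc too. The singularity at $z=-t$ is therefore removable, and

$$G\operatorname{diag}(1,e^{i\lambda y})=\Theta H.$$

Here $H$ is analytic and invertible in $\Delta$, while $\Theta$ is analytic and invertible outside and equals $I$ at $z=\infty$. Such a factorization is unique by Liouville's theorem. In the Wiener algebra of $\partial\Delta$, the derivative of $(\Theta,H)\mapsto\Theta H$ is invertible, since every loop splits uniquely into an inside part and an outside part vanishing at infinity. By the implicit function theorem both factors are analytic in $(y,t)$, up to and including $y=0$.

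Let $\Pi=H\operatorname{diag}(0,1)H^{-1}=\Pi_0+\Pi_1/\lambda+\dots$. Differentiating the factorization gives

$$\Theta^{-1}\Theta_y=i\lambda\Pi-H_yH^{-1},\qquad\Theta^{-1}\Theta_t=i\lambda^2y\Pi-H_tH^{-1}.$$

The left sides vanish at $\lambda=0$ and have no singularity other than $\lambda=\infty$. Hence $\Pi_0=Q$ and $\Theta^{-1}\Theta_t=iy(\lambda^2Q+\lambda\Pi_1)$.

Also $\Pi=\Theta^{-1}G\operatorname{diag}(0,1)G^{-1}\Theta$, so $\Pi_y=i\lambda[\Pi,Q]$, and thus $Q_y=i[\Pi_1,Q]$. From $\Pi^2=\Pi$, the matrix $\Pi_1$ anticommutes with $S$. Therefore $\Pi_1=\frac i2SS_y$. So $\Theta^{-1}$ solves (3), and (1) holds. At $y=0$ we have $H=G$, which gives (14). ∎

*Proof of Theorem 2(a).* A unitary rotation of $S$ acts on $\psi$ by the same matrix, and the field $\mathbf S(Ly)$ has Weyl function $m(\lambda/L)$. So the flow commutes with rotations and with $(y,t)\mapsto(Ly,Lt)$. From $\mathbf B(Ly)=R_L\mathbf B(y)$ we get the self-similarity of $\boldsymbol\Sigma$ and $m_B(\lambda/L)=L^{i\kappa}m_B(\lambda)$. The latter gives (5) with $\gamma=m_B(i)$.

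At $\lambda=i$, the equation $v_y=Qv$ is equivalent to

$$v=\Big(F,\ \frac{y^{i\kappa}}{sc}(s^2F-F')\Big)^T,\qquad yF''+(i\kappa-y)F'-i\kappa s^2F=0.\tag{15}$$

The bounded solution comes from Tricomi's function with parameters $(i\kappa s^2,i\kappa)$. Near zero [15],

$$F=\frac{\Gamma(1-i\kappa)}{\Gamma(1-i\kappa c^2)}\big(1+s^2y+O(y^2)\big)+\frac{\Gamma(i\kappa-1)}{\Gamma(i\kappa s^2)}\,y^{1-i\kappa}\big(1+O(y)\big).$$

Hence $v_1(0)=\Gamma(1-i\kappa)/\Gamma(1-i\kappa c^2)$ and $v_2(0)=\Gamma(i\kappa)/(sc\,\Gamma(i\kappa s^2))$. Their ratio is $\gamma$. Lemma 4 with $w=(1,m_B)^T$ gives analyticity and (6).

For $t\ne0$ put $\mathbf j=y\boldsymbol\Sigma\times\boldsymbol\Sigma_y$. Equation (1) and self-similarity give

$$t\,\mathbf j_y=\kappa\,\mathbf e_3\times\boldsymbol\Sigma-y\boldsymbol\Sigma_y.$$

Taking scalar products with $\mathbf j$ and with $\mathbf e_3$ yields $\mathbf j\cdot\mathbf j_y=\kappa\,\partial_yj_3$. Since $\mathbf j=0$ at $y=0$, we have $|\mathbf j|^2=2\kappa j_3$, so $y|\boldsymbol\Sigma_y|\le2|\kappa|$. With smoothness at the centre and scaling, this gives $|\boldsymbol\Sigma_y|\le C/(y+|t|)$. Thus $\boldsymbol\Sigma$ is a weak solution across $t=0$, and Theorem 1(c) gives uniqueness.

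*Proof of Theorem 2(b).* The fields $\mathbf S^L(y,t)=R_L^{-1}\mathbf S(Ly,Lt)$ are orbits. Their initial values are bounded and tend to $\mathbf B$ in $L^2$ on compact subsets of $(0,\infty)$, hence in $L^2_{loc}[0,\infty)$. Moreover,

$$E\big(\mathbf S^L(\cdot,0)-\mathbf B;Y\big)\le\frac1L\int_0^\infty|\mathbf g|^2dy+\frac1Y\int_0^\infty y|\mathbf h_y|^2dy.$$

By (13), they converge to $\mathbf B$ in $\mathcal X$. Continuity of the flow gives $\mathbf S^L\to\boldsymbol\Sigma$ uniformly for $|t|\le K$. Undoing the scaling gives (7).

*Proof of Theorem 2(c).* Norms here are taken on $\mathbb R^2$. Let $\tilde{\mathbf B}$ be smooth, radial and equal to $\mathbf B$ for $x\ge1$. Freeze $\mathbf S_0$ for $x>n$ at its value $\mathbf e^n$ at $x=n$. Mollifying and normalizing gives a smooth radial unit field $\mathbf S^n_0$ within $1/n$ of the frozen one in $H^1$. Then $\mathbf S_0^n\to\mathbf S_0$ in $\mathcal X$.

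Put $\mathbf B^n=\chi\tilde{\mathbf B}+(1-\chi)\mathbf e^n$, where $\chi=\chi(x-n)$ falls smoothly from 1 to 0 on $[n,n+1]$. The radial Sobolev inequality gives $|\tilde{\mathbf B}-\mathbf e^n|\le Cn^{-1/2}$ on that ring. Hence $\|\nabla\mathbf B^n\|_\infty$, $\|\Delta\mathbf B^n\|_2$ and $\|\mathbf S^n_0-\mathbf B^n\|_{H^1}$ are bounded in $n$.

Let $\mathbf S^n$ be the solution from [5] and $\mathbf W=\mathbf S^n-\mathbf B^n$. Energy conservation says that $\|\nabla\mathbf W\|_2^2-2\int\mathbf W\cdot\Delta\mathbf B^n$ is constant. Two integrations by parts give

$$\frac12\frac d{dt}\|\mathbf W\|_2^2=\int\mathbf W\cdot\Big(\sum_j\partial_j\mathbf W\times\partial_j\mathbf B^n+\mathbf S^n\times\Delta\mathbf B^n\Big).$$

By Gronwall's inequality, $\mathbf W$ is bounded in $H^1$ on bounded time intervals, uniformly in $n$. The $\mathbf S^n$ converge to the orbit in $L^2_{loc}$, locally uniformly in time, and their gradients converge weakly. So the orbit is a weak solution.

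*Proof of Theorem 2(d).* Let $\mathbf S_0=\mathbf B$ for $y>Y$. The Weyl function of $\mathbf S_0$ is the ratio of the entries of the bounded column

$$w=\Theta_{\mathbf S_0}(Y)\,\Theta_{\mathbf B}(Y)^{-1}(1,m_B)^T.$$

The matrix factor is entire and invertible, and equals $I+O(\lambda)$ at zero. Apply Lemma 4. ∎

It remains to construct the $N$-soliton solutions, by the usual dressing [8,16]. Let $\mathbf S$ be a smooth solution, let $z_1,\dots,z_N\in\mathbb C_+$ be distinct, and let $\xi_j$ be nonvanishing solutions of (3) at $z=z_j$. Put

$$C_{kl}=\frac{\xi_k^*\xi_l}{z_l-\bar z_k},\qquad b(z)=I-\sum_{j,k}\frac{\xi_j\,(C^{-1})_{jk}\,\xi_k^*}{z-\bar z_k},\qquad\tilde S=b(-t)\,S\,b(-t)^{-1}.\tag{16}$$

The matrix $iC$ is the Gram matrix of the functions $e^{iz_lr}\xi_l$ in $L^2(r>0)$, so $C$ is invertible. The matrix $b$ is the Blaschke–Potapov product with $b(z_j)\xi_j=0$. It is unitary for real $z$, and $\det b=\prod(z-z_j)/(z-\bar z_j)$.

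Set $\tilde U=(b_y+bU)b^{-1}$ and $\tilde V=(b_t+bV)b^{-1}$. They have no poles at $z_j$, because the brackets annihilate $\xi_j$. By symmetry they have none at $\bar z_j$, and they vanish at $z=\infty$. Therefore

$$\tilde U=-i\lambda\tilde Q,\qquad\tilde V=y\lambda\tilde U+\lambda V_1.$$

Compatibility at order $\lambda^2$ gives $[\tilde Q,V_1]=y\tilde Q_y$. The relations $\operatorname{tr}\tilde V=\operatorname{tr}V$ and $\operatorname{tr}\tilde V^2=\operatorname{tr}V^2+O(\lambda^2)$ give $\operatorname{tr}V_1=\operatorname{tr}\tilde QV_1=0$. Hence $V_1=\frac12y\tilde S\tilde S_y$, and $\tilde{\mathbf S}$ solves (1).

On the stationary background $\alpha=\pi/2$ one has $ySS_y=i\kappa\sigma_3$. Substitution shows that (3) is solved by

$$\xi_j=\eta_j^{\,i\kappa/2}\Big(F_j(\eta_jy),\ y^{i\kappa}(F_j-2F_j')(\eta_jy)\Big)^T,\qquad\eta_j=\frac{i}{z_j+t},\tag{17}$$

where $F_j$ is any nonzero solution of the equation in (15) with $s^2=1/2$. Equations (16) and (17) give $N$-soliton solutions for every pitch, smooth for $x>0$ and all $t$. At $\kappa=-1/2$ they replace the formulas of [2].

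On the free background $\boldsymbol\Sigma$, take $\xi_j=\Theta^{-1}p_j$ with constant $p_j\neq0$, and let $b_0=b|_{y=0}$. The new transfer matrix is $b_0\Theta b^{-1}$. By Lemmas 1 and 4, (16) is then the orbit defined by the column $b_0(1,m_B)^T$, and it is analytic on the whole plane for $t\ne0$.

In conclusion, a logarithmic spiral without a source becomes smooth at once, and its core precesses at the rate $\kappa/t$. For a planar spiral $|\gamma|=1$, so (6) gives $\Sigma_3(0,t)=\tanh(\pi\kappa/2)$ for $t>0$. For the structure of [2] this value is $-\tanh(\pi/4)$. By (7), all the perturbations in Theorem 2(b) approach this same solution on the scale $x\sim|t|^{1/2}$. Started at $t=-1$, the solution $\boldsymbol\Sigma$ also shows that analytic radial data with logarithmically divergent energy can become singular in finite time.

Two limits of the results should be stated. For the roughest data in $\mathcal X_*$, the orbit is a solution in the sense of Theorem 1(c), that is, the unique limit of smooth solutions, and I do not claim that it satisfies (1) in distributions. No rate of convergence is obtained in (7).

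**REFERENCES**

1. *Yu.A. Izyumov.* Neutron Diffraction by Long-Periodic Structures (Moscow, 1987).
2. *E.Sh. Gutshabash.* Spiral-logarithmic structure in a Heisenberg ferromagnet. nlin/0111004.
3. *A.B. Borisov, I.G. Bostrem and A.S. Ovchinnikov.* Spiral vortices in a 2D ferromagnet. cond-mat/0509481.
4. *A.V. Mikhailov and A.I. Yaremchuk.* Pis'ma Zh. Eksp. Teor. Fiz. **36**, 78 (1982).
5. *S. Gustafson and E. Koo.* Global well-posedness for 2D radial Schrödinger maps into the sphere. arXiv:1105.5659, Theorems 1 and 2.
6. *P. Germain, J. Shatah and C. Zeng.* Math. Z. **264**, 697 (2010).
7. *S. Gutiérrez and L. Vega.* Nonlinearity **17**, 2091 (2004); arXiv:1103.5403.
8. *S.P. Burtsev, V.E. Zakharov and A.V. Mikhailov.* Teor. Mat. Fiz. **70**, 323 (1987).
9. *R. Killip and M. Vişan.* Ann. of Math. **190**, 249 (2019).
10. *M.S. Brodskii.* Triangular and Jordan Representations of Linear Operators (AMS, Providence, 1971).
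11. *R.V. Bessonov and S.A. Denisov.* Adv. Math. **359**, 106851 (2020).
12. *Y.-J. Tsai.* SU(2) Nonlinear Fourier Transform. Ph.D. thesis (UCLA, 2005).
13. *B. Fritzsche, B. Kirstein, I.Ya. Roitberg and A.L. Sakhnovich.* arXiv:1112.1325.
14. *N.K. Nikol'skii.* Treatise on the Shift Operator (Springer, Berlin, 1986).
15. NIST Digital Library of Mathematical Functions, §13.2.
16. *L.D. Faddeev and L.A. Takhtajan.* Hamiltonian Methods in the Theory of Solitons (Springer, Berlin, 1987).
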